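\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\pl}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Curl}{Curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Goldreich--Weber stars and vorticity]{Time-Asymptotics of Flows with Vorticity near Self-Similar Goldreich--Weber Stars}
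\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every self-similarly expanding Goldreich--Weber star with a physical vacuum boundary is asymptotically stable for the mass-critical Euler--Poisson equations, up to the motion of the center of mass, under small perturbations of zero energy. The perturbations need not be symmetric or irrotational, and the profile need not be close to the Lane--Emden star. Stability was previously known for irrotational perturbations of profiles close to the Lane--Emden star. We also show that perturbations of positive energy expand for all time at a linear rate, that those of negative energy stop expanding and contract, and that the corresponding collapsing stars are unstable under every non-homologous perturbation.
\end{abstract}
\maketitle

\section{Introduction}
This paper studies the large time behavior of a self-gravitating gas surrounded by vacuum. The motion is governed by the following free boundary problem for the Euler--Poisson equations:
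\begin{subequations}\label{EP}\begin{align}
&\pl_t\rho+\dv(\rho u)=0 &&\text{in }\Omega(t),\\
&\rho(\pl_tu+u\cdot\na u)+\na\rho^{4/3}=-\rho\na\Phi[\rho] &&\text{in }\Omega(t),\\
&\rho>0\ \text{ in }\Omega(t),\qquad \rho=0 &&\text{on }\Gamma(t)=\pl\Omega(t),\\
&\mathcal V(\Gamma(t))=u\cdot n,\\
&(\rho,u)=(\rho_0,u_0) &&\text{on }\Omega(0).
\end{align}\end{subequations}
Here $\rho$ is the density, $u$ the velocity, $\Omega(t)\subset\mathbb R^3$ the region filled by the gas, and $\Phi[\rho]=-|x|^{-1}*\rho$ the gravitational potential. The vacuum boundary $\Gamma(t)$ has outer normal $n$ and normal velocity $\mathcal V(\Gamma(t))$. We impose the physical vacuum condition
\be\label{pv}
-\infty<\na_n(\rho^{1/3})<0\quad\text{on }\Gamma(t).
\ee
The exponent $4/3$ is mass-critical: the scaling symmetry of \eqref{EP} preserves the total mass $M$. The center of mass moves on a line, $\vartheta(t)=\vartheta_0+t\vartheta_1$, and the energy $E$ in its frame is conserved, where
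\[
(\vartheta_0,\vartheta_1)=\frac1M\int (x,u_0)\rho_0\,dx,\qquad
E=\int\Big(\frac12\rho|u-\vartheta_1|^2+3\rho^{4/3}+\frac12\rho\Phi[\rho]\Big)dx .
\]

Goldreich and Weber \cite{GW} found homologous solutions of \eqref{EP} (see also \cite{Ma,FL}):
\be\label{GW}
\rho=\la(t)^{-3}w^3\big(x/\la(t)\big),\qquad u=\frac{\dot\la(t)}{\la(t)}x,\qquad \la^2\ddot\la=\delta .
\ee
Here $\delta$ is a constant and $w=w(r)$ is a radial function on the unit ball $B$ with
\be\label{profile}
\Delta w+\pi w^3+\tfrac34\delta=0\ \text{ and }\ w>0\ \text{ in }B,\qquad w(1)=0,\quad w'(1)<0 .
\ee
The profiles with $\delta<0$ form a family which starts from the Lane--Emden star at $\delta=0$ and ends at a limiting profile with $w'(1)=0$. For each of them, an initially expanding solution \eqref{GW} grows linearly if $E>0$ and falls back if $E<0$. These two behaviors are separated by the \emph{self-similarly expanding star}, which has $E=0$ and radius
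\be\label{barla}
\bar\la(t)=\big(1+\tfrac32bt\big)^{2/3},\qquad b=\sqrt{-2\delta}.
\ee

Had\v zi\'c and Jang \cite{HJ1} proved that the self-similar star is stable under radial perturbations of zero energy, provided that $\delta$ is close to zero. Had\v zi\'c, Jang and Lam \cite{HJL} removed the radial symmetry. For linearly expanding stars their result allows general perturbations. For self-similar stars it requires that the perturbation be \emph{irrotational}, that it have the energy and momentum of the star, and that $\delta$ be \emph{close to zero}. We know of no later result removing these restrictions; see the recent account in \cite{CL}, and \cite{JL} for radial motions of elastic bodies. Two difficulties lie behind them. With vorticity, the linearized operator has an infinite-dimensional kernel, so the perturbation of the flow map cannot be expected to decay. For $\delta$ away from zero, its spectrum can no longer be obtained by perturbation from the Lane--Emden star.

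We remove these restrictions here. For every $\delta<0$, every profile \eqref{profile} and every small perturbation with $E=0$, we show that the solution is global and that
\[
\Gamma(t)=\vartheta_0+t\vartheta_1+\bar\la(t)\Big(\pl B+O(1)\sqrt{\cE(0)}\,(1+t)^{-\kappa}\Big)
\]
for some $\kappa>0$, where $\cE(0)$ is the norm \eqref{norm} of the initial perturbation. The rescaled density and velocity converge at the same rate. In the same neighborhood, the solutions with $E>0$ are global and expand linearly, and those with $E<0$ reach a radius of order $1/|E|$ and then contract. By reversing time, we also show that no non-homologous solution can stay close to a collapsing Goldreich--Weber star with $\delta<0$ until the collapse.

Our starting point is the work of Zeng \cite{Z1} on the Euler equations with damping. In the one-dimensional problem studied there, the perturbation of the flow map tends to a constant shift. The shift is found from an exact equation for the center of mass, and the remainder decays because it is controlled by its gradient. Higher order estimates come from dividing the equation by the density and differentiating in space, which raises the power of the weight. We use both ideas. In similarity variables, \eqref{EP} becomes a damped system. The neutral shifts are now the relabelings of particles which preserve $w^3dy$, and the exact equation which governs them is Cauchy's vorticity formula. This formula, the center of mass and the moment of inertia together control every direction in which the linearized operator fails to be positive. Hence the Lagrangian velocity decays, and the flow map converges to a relabeling of the Goldreich--Weber flow. The positivity in the remaining directions is proved for the whole family from a Pohozaev identity.

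For the local theory of physical vacuum problems we refer to \cite{CS,JM,GL}. Global solutions with linear expansion were constructed in \cite{HJ2,HJ3,SS}. Flows with damping near Barenblatt solutions were studied in \cite{LuoZ,Z2,Z3}; in \cite{Z3}, too, global existence rests on the time integrability of the Lagrangian velocity perturbation. Our weighted energies and curl estimates follow \cite{CS,JM,Z2}, and the treatment of gravity by rotations and a div--curl system follows \cite{HJ3,HJL}. The normalization by the moment of inertia is McGehee's \cite{Mc}, from celestial mechanics. The spectral argument combines a reduction from \cite{LZ} with comparison functions of the kind used in \cite{Kw,OS}.

{\bf Notations}. We fix $\delta<0$, a profile $w$ satisfying \eqref{profile}, and an integer $N\ge21$. Positive constants $c$, $C$ depend only on these, and further dependence is displayed, as in $C(\mu)$. We set
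\[
\langle f,g\rangle_m=\int_Bw^mf\cdot g\,dy,\qquad \|f\|_m^2=\langle f,f\rangle_m ,
\]
and omit the index when $m=3$. The identity map of $B$ is written $y$, and $\cI=\|y\|^2$. For vector fields, $(\na f)_{ij}=\pl_jf_i$ and $\Curl f=\na f-\na f^T$. In integrals involving two points, $[f]=f(y)-f(z)$.

\section{The expanding motions}\label{sec2}
The profile $w$ is a smooth function of $|y|^2$ on $\bar B$, comparable with $1-|y|$. A radial harmonic function in $B$ is constant, so \eqref{profile} gives
\be\label{bern}
4w+\Phi[w^3]+\tfrac\delta2|y|^2=\bar c\quad\text{in }B .
\ee
Let the initial density be given by a diffeomorphism $\eta_0:B\to\Omega(0)$ through $\rho_0(\eta_0)\det\na\eta_0=w^3$. In particular $M=\int_Bw^3dy$. Let $\eta(y,t)$ be the flow of $u$ starting from $\eta_0$. Then
\be\label{dens}
\rho(\eta,t)\det\na\eta=w^3 .
\ee
Put $W(F)=3(\det F)^{-1/3}$, $K(x)=x/|x|^3$ and $(\cD_mS)_i=w^{-m}\pl_j(w^{m+1}S_{ij})$. Problem \eqref{EP} becomes
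\be\label{lag}
\eta_{tt}+\cU'(\eta)=0,\qquad \cU'(\eta)=-\cD_3W'(\na\eta)+G[\eta],\qquad G[\eta]=\int_BK([\eta])w^3(z)\,dz .
\ee
Here $\cU'$ is the gradient, with respect to $\langle\cdot,\cdot\rangle$, of the potential energy
\[
\cU(\eta)=\int_Bw^4W(\na\eta)\,dy-\frac12\iint\frac{w^3(y)w^3(z)}{|[\eta]|}\,dy\,dz .
\]
In Eulerian terms $\cU'(\eta)=\big(\na(4\rho^{1/3}+\Phi[\rho])\big)\circ\eta$. The functional $\cU$ is homogeneous of degree $-1$, and $\cU'(y)=-\delta y$ by \eqref{bern}. Hence $\cU(y)=\delta\cI$.

We separate the position, the size and the shape of the star by setting
\[
\la^2=\frac{\|\eta-\vartheta\|^2}{\cI},\qquad \xi=\frac{\eta-\vartheta}{\la}=y+\theta,\qquad
s=\int_0^t\la^{-3/2}dt,\qquad v=\xi_s,\qquad \nu=\frac{\la_s}{\la}.
\]
Then $\eta_t-\vartheta_1=\la^{-1/2}(\nu\xi+v)$, and \eqref{lag} takes the form
\be\label{eq}
v_s+\frac\nu2v+\Lambda\xi+\cU'(\xi)=0,\qquad \Lambda=\nu_s-\frac{\nu^2}2=\la^2\ddot\la,
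\ee
with the constraints
\be\label{con}
\int_Bw^3\xi\,dy=0,\qquad \|\xi\|^2=\cI .
\ee
These imply $\langle\xi,v\rangle=0$ and $\langle\xi,v_s\rangle=-\|v\|^2$. Pairing \eqref{eq} with $\xi$, and writing the energy in the new variables, we get
\be\label{id}
\cI\Lambda=\|v\|^2+\cU(\xi),\qquad
\la E=\frac{\cI\nu^2}{2}+\frac{\|v\|^2}2+\cU(\xi),\qquad
\cI\nu_s=\la E+\frac{\|v\|^2}{2}.
\ee
Let $\cB(F,H)=F^TH-H^TF$ and define the Lagrangian vorticity
\be\label{om}
\omega=\cB(\na\xi,\na v)=\Curl v+\cB(\na\theta,\na v).
\ee
Since $\Lambda\xi+\cU'(\xi)$ is a gradient composed with $\xi$, equation \eqref{eq} yields Cauchy's formula
\be\label{cauchy}
\omega_s=-\frac\nu2\omega,\qquad\text{that is,}\qquad \pl_s(\la^{1/2}\omega)=0 .
\ee
The scaling $\eta\mapsto\mu\eta(y,\mu^{-3/2}t)$ leaves $\xi$, $v$, $\nu$ and $\la E$ unchanged. In this section we use it to arrange that $\la(0)=1$.

\subsection{Main results}
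A rotation $O$ acts on vector fields by $f\mapsto O^{-1}f(O\,\cdot)$, and in the same way on each index of a tensor field. Let $L_1,L_2,L_3$ be the generators of this action, so that $L_i$ is $(y\times\na)_i$ plus a constant matrix. The $L_i$ are skew-symmetric for each $\langle\cdot,\cdot\rangle_m$, commute with $\na$ and $\cD_m$, and annihilate the vector field $y$. We write $L^\beta$ for a product of $|\beta|$ of them, and call $k+|\beta|$ the order of $Z=\na^kL^\beta$. Set
\begin{gather*}
\|f\|_{X^n}^2=\sum_{k+|\beta|\le n}\|\na^kL^\beta f\|_{3+k}^2,\qquad
\|f\|_{Y^n}^2=\sum_{k+|\beta|\le n}\|\na^kL^\beta f\|_{4+k}^2,\\
\|f\|_\cH^2=\|f\|^2+\|\na f\|_4^2 .
\end{gather*}
Note that $\|\na f\|_{Y^{n-1}}\le\|f\|_{X^n}$. The size of the perturbation is measured by
\be\label{norm}
\cE=\|v\|_{X^N}^2+\|\theta\|_{X^N}^2+\|\na\theta\|_{Y^N}^2+\|\omega\|_{Y^N}^2 .
\ee
Solutions are always understood to have $\cE$ locally bounded in time.

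\begin{thm}\label{thm1}
There are constants $\ep_0>0$, $\kappa\in(0,1/2)$ and $C$ such that the following holds whenever $\cE(0)\le\ep_0^2$ and $\dot\la(0)>0$.

{\rm(i)} If $E=0$, then \eqref{lag} has a unique global solution and $\cE(t)\le C\cE(0)$. There is a diffeomorphism $\xi_\infty$ of $\bar B$, preserving the measure $w^3dy$, such that
\be\label{rate}
\|\xi(t)-\xi_\infty\|_{X^{N-1}}+\|v(t)\|_{X^{N-1}}\le C\sqrt{\cE(0)}\,(1+t)^{-\kappa},\qquad t\ge0 .
\ee

{\rm(ii)} If $E>0$, then \eqref{lag} has a unique global solution and $\cE(t)\le C\cE(0)$. As $t\to\infty$, $\la(t)/t\to\sqrt{2E/\cI}$ and $\xi(t)$ converges in $X^N$.

{\rm(iii)} If $E<0$, then \eqref{lag} has a unique solution with $\cE(t)\le C\cE(0)$ on a finite interval $[0,T_*]$. On this interval $\la$ increases to a maximum $\la_{\max}$ and then decreases to $\la_{\max}/2$, and $|E\la_{\max}-\delta\cI|\le C\cE(0)$.
\end{thm}

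For the original problem \eqref{EP}, part (i) gives the asymptotics of the density, the velocity and the vacuum boundary. Let $(\bar\rho,\bar u)$ be the solution \eqref{GW} with radius $\bar\la$, and let $\bar\Gamma(t)=\bar\la(t)\pl B$.

\begin{thm}\label{thm2}
Let $\cE(0)\le\ep_0^2$, $\dot\la(0)>0$ and $E=0$. Then \eqref{EP} has a global solution satisfying \eqref{pv}. With $\bar\eta=\bar\la\,\xi_\infty$ and $\mathscr G(t)=\sqrt{\cE(0)}\,(1+t)^{-\kappa}$, we have in $B\times[0,\infty)$
\begin{subequations}\begin{align}
&|\rho(\eta,t)-\bar\rho(\bar\eta,t)|\le C\bar\rho(\bar\eta,t)\,\mathscr G(t),\label{e1}\\
&|u(\eta,t)-\vartheta_1-\bar u(\bar\eta,t)|\le C(1+t)^{-1/3}\mathscr G(t),\label{e2}\\
&|\eta-\vartheta(t)-\bar\eta|\le C\bar\la(t)\,\mathscr G(t).\label{e3}
\end{align}\end{subequations}
In particular, the Hausdorff distance between $\Gamma(t)$ and $\vartheta(t)+\bar\Gamma(t)$ is at most $C\bar\la(t)\mathscr G(t)$.
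\end{thm}

\begin{rmk}
The stability theorem of \cite{HJL} for self-similar stars concerns the case $E=0$, $\omega=0$, with $|\delta|$ small. Theorems \ref{thm1} and \ref{thm2} allow vorticity and angular momentum, and cover every profile with $\delta<0$ and a physical vacuum boundary. In {\rm(ii)}, the new point is that $\ep_0$ does not depend on $E$, so the perturbation may be much larger than the energy. We do not treat the limiting profile with $w'(1)=0$, and we do not determine the best $\kappa$.
\end{rmk}

\subsection{Proof of Theorem \ref{thm1}}
We use the local theory of Jang and Masmoudi \cite{JM}, in its form for the Euler--Poisson equations \cite{HJ3,HJL} (see also \cite{GL}):

\emph{Suppose that the norms of $\eta,\eta_t$ in $X^N$ and of $\na\eta,\cB(\na\eta,\na\eta_t)$ in $Y^N$ are at most $R$ at $t=0$, and that $\na\eta_0$ is uniformly close to the identity matrix $I$. Then, for some $T=T(R)>0$, equation \eqref{lag} has a unique solution on $[0,T]$ for which these four norms are bounded.}

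The norms in those papers are written with radial and angular derivatives near $\pl B$. They are equivalent to ours, since $\na$ is a smooth combination of such derivatives there. By scaling and Galilean invariance, a solution can be continued as long as $\cE$ is small and $\la$, $1/\la$ and $|\nu|$ are bounded.

The second variation of $\cU+\frac\delta2\|\cdot\|^2$ at $\xi$ is
\[
\cQ_\xi(f)=\int_Bw^4W''(\na\xi)(\na f,\na f)\,dy+\delta\|f\|^2+\frac12\iint [f]\cdot K'([\xi])[f]\,w^3(y)w^3(z)\,dy\,dz,
\]
and a direct computation gives
\be\label{W2}
W''(I)(H,H)=|H|^2+\tfrac13(\tr H)^2-\tfrac12|H-H^T|^2 .
\ee
For scalar functions on $B$ with $\|\sigma\|_{-2}<\infty$, let
\[
Q(\sigma)=\tfrac43\|\sigma\|_{-2}^2+\int_B\sigma\,\Phi[\sigma]\,dy .
\]
The first two lemmas concern the profile.

\begin{lem}\label{lemC}
{\rm(a)} If $\sigma\ne0$ and $\int\sigma=\int y_i\sigma=\int|y|^2\sigma=0$ for $i=1,2,3$, then $Q(\sigma)>0$.

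{\rm(b)} For all vector fields $f\in\cH$,
\[
\cQ_y(f)\ge c\|f\|_\cH^2-C\Big(\|\Curl f\|_4^2+\Big|\int_Bw^3f\,dy\Big|^2+\langle f,y\rangle^2\Big).
\]
\end{lem}

\begin{lem}\label{lemR}
Let $\xi\in X^{N-1}$ be sufficiently close to $y$ in $C^1(\bar B)$. If $\xi$ satisfies \eqref{con} and $\Lambda\xi+\cU'(\xi)=0$ for a constant $\Lambda$, then $\xi$ maps $\bar B$ onto itself and preserves $w^3dy$, and $\Lambda=\delta$.
\end{lem}

The other two lemmas concern a solution on an interval $0\le s\le s_*$ on which
\be\label{ap}
\|\theta(s)\|_{X^N}+\|v(s)\|_{X^{N-1}}+\int_0^s\|v\|_{X^{N-1}}\,d\tau\le\ep_1 .
\ee
Here $\ep_1>0$ is a small constant, fixed in their proofs.

\begin{lem}\label{lemA}
Assume \eqref{ap}, $\nu(0)>0$, and $\la|E|\le\ep_1$ on $[0,s_*]$. Then on this interval
\be\label{stage1}
\frac b2\le\nu\le2b,\qquad \cE\le C\cE(0),\qquad \|v\|_{X^{N-1}}\le C\la^{-3\kappa/2}\sqrt{\cE(0)},
\ee
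where $C$ and $\kappa\in(0,1/2)$ do not depend on $s_*$.
\end{lem}

\begin{lem}\label{lemB}
Assume \eqref{ap}. If $\nu\ge-2b$ on $[s_1,s_*]$ and $s_*-s_1\le\ell$, then $\cE(s)\le C(\ell)\cE(s_1)$ on $[s_1,s_*]$.
\end{lem}

We record the weighted inequalities that will be needed. Hardy's inequality (cf. \cite{KMP}) states that, for $m>-1$,
\be\label{hardy}
\|f\|_m\le C(m)\big(\|\na f\|_{m+2}+\|f\|_{L^2(|y|<1/2)}\big).
\ee
It shows that $\cH$ embeds compactly in $X^0$. It also shows that, for $m>0$, compactly supported functions are dense for the norm $\|f\|_m+\|\na f\|_{m+1}$, so no boundary terms occur below. Moreover,
\be\label{Dm}
\|\cD_mS\|_m\le C(m)\big(\|\na S\|_{m+2}+\|S\|_{m+2}\big).
\ee
The Sobolev inequalities on spheres and along radii bound $w^{k/2}|g|$ on $\{|y|\ge1/2\}$ by $C\sum_{|\beta|\le2}(\|L^\beta g\|_k+\|\na L^\beta g\|_k)$. Applying \eqref{hardy} five times, and the usual Sobolev inequality in the interior, we get
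\be\label{sob}
\|w^{k/2}\na^kL^\beta f\|_{L^\infty}\le C\|f\|_{Y^{k+|\beta|+8}} .
\ee
Smooth functions on $\bar B$ are dense in our spaces, by dilation and mollification. Hence $X^9\subset C^1(\bar B)$.

Let $Z_1,\dots,Z_p$ have total order at most $N+1$ and contain $k$ gradients altogether, and let $Z_1$ have the largest order, $n$. Since $(N+1)/2+8\le N-2$, \eqref{sob} gives
\be\label{prod}
\big\||Z_1f_1|\cdots|Z_pf_p|\big\|_{4+k}\le C\|f_1\|_{Y^n}\prod_{i\ge2}\|f_i\|_{Y^{N-2}} .
\ee
In particular $Y^{N-1}$ is an algebra.

Integration by parts gives $\|L_ig\|_m^2\le\|g\|_m\|L_i^2g\|_m$ and $\|\na g\|_{m+1}^2\le\|g\|_m\|\cD_m\na g\|_m$. With \eqref{Dm}, these imply $\|f\|_{X^n}^2\le C\|f\|_{X^{n-1}}\|f\|_{X^{n+1}}$, and hence
\be\label{int}
\|f\|_{X^{N-1}}\le C\|f\|_{X^0}^{1/N}\|f\|_{X^N}^{1-1/N}.
\ee
The same holds with $Y$ in place of $X$. Next, $\|g\|_m^2\le\|g\|_{m-1}\|g\|_{m+1}$ and \eqref{hardy} give $\|f\|_{X^N}^2\le C(\|\na f\|_{Y^N}+\|f\|_{Y^N})\|f\|_{Y^N}$. Also $\|f\|_{Y^N}\le C(\|\na f\|_{Y^{N-1}}+\|f\|)$, since $|L_ig|\le C(|\na g|+|g|)$. Using \eqref{int} for $Y$, we obtain for every $\mu>0$
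\be\label{ehr}
\|f\|_{X^N}\le\mu\|\na f\|_{Y^N}+C(\mu)\|f\|_\cH .
\ee

Finally, for every $\mu\in(0,1/2)$,
\be\label{frac}
\iint\frac{|[f]|^2}{|y-z|^{7/2}}w^3(y)w^3(z)\,dy\,dz\le C\mu\|\na f\|_4^2+C(\mu)\|f\|^2 .
\ee
Indeed, if $|y-z|\le\mu\max(1-|y|,1-|z|)$, then $w$ has comparable values on the segment from $y$ to $z$. Integrating $\na f$ along it, we see that such pairs contribute at most $C\mu\|\na f\|_6^2$. For the other pairs we use $|[f]|\le|f(y)|+|f(z)|$. They contribute at most $C\mu^{-1/2}\|f\|_{5/2}^2$, and $\|f\|_{5/2}^2\le\|f\|_2\|f\|\le C\|f\|_\cH\|f\|$ by \eqref{hardy}.

By \eqref{frac}, $|\cQ_\xi(f)|\le C\|f\|_\cH^2$ when $\na\theta$ is uniformly small. Since $y$ is a critical point of $\cU+\frac\delta2\|\cdot\|^2$ and $\|\xi\|=\|y\|$, Taylor's formula and \eqref{id} give, under \eqref{ap},
\be\label{mod}
|\cU(\xi)-\delta\cI|+|\Lambda-\delta|+\big|\nu^2-b^2-2\la E/\cI\big|\le C\big(\|\theta\|_\cH^2+\|v\|^2\big).
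\ee

We now deduce the theorem from the four lemmas. The left side of \eqref{ap} is continuous in $s$, because $\theta$ is Lipschitz in $X^N$, $v$ is Lipschitz in $X^0$, and \eqref{int} holds. Consider an interval $[0,s_*]$ on which \eqref{ap} holds. If $E<0$, we also stop at the first time $T_*$ at which $\la$ equals half of its maximum over earlier times. Let $s_1$ be the first time at which $\la|E|\ge\ep_1$, and $s_1=s_*$ if there is none. If $s_1>0$, Lemma \ref{lemA} applies on $[0,s_1]$.

The length of $[s_1,s_*]$ is bounded in terms of $\ep_1$. Indeed, if $E>0$, then $\nu^2\ge b^2/2+2\la E/\cI$ by \eqref{mod}. So $\nu$ stays positive, and
\[
s_*-s_1=\int_{\la(s_1)}^{\la(s_*)}\frac{d\la}{\la\nu}\le C\ep_1^{-1/2}.
\]
If $E<0$, then $|\nu|\le2b$ by \eqref{mod}. On $(s_1,s_*)$ we have $\la|E|\ge\ep_1/2$, so $\cI\nu_s\le-\ep_1/4$ by \eqref{id}. Thus $s_*-s_1\le16b\cI/\ep_1$.

Lemmas \ref{lemA} and \ref{lemB} now show that $\cE\le C(\ep_1)\cE(0)$ on $[0,s_*]$, and that the left side of \eqref{ap} is at most $C(\ep_1)\ep_0$. For small $\ep_0$ this improves \eqref{ap}. Moreover $\la\ge1/2$, and
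\be\label{kepler}
\dot\la^2=\nu^2/\la=2E/\cI+O(1/\la),
\ee
so $\la$ and $\nu$ are bounded on bounded intervals of $t$. Hence the solution exists and satisfies these estimates for all $t$ if $E\ge0$, and up to $T_*$ if $E<0$.

If $E<0$, then $s$ is bounded, and so is $\la$ by \eqref{kepler}. Thus $T_*<\infty$. Since $\Lambda<0$, $\la$ is concave in $t$, and \eqref{mod} at $\nu=0$ gives the bound on $\la_{\max}$. This proves (iii). If $E>0$, then $\dot\la>0$ and $\nu^2\ge2\la E/\cI$, so $\la\to\infty$. Then \eqref{kepler} gives the limit of $\la/t$. The variable $s$ ranges over a bounded interval, so $\xi$ converges in $X^N$. This proves (ii).

If $E=0$, then \eqref{stage1} holds for all time. Since $(\la^{3/2})_t=3\nu/2$, the quantity $\la^{3/2}$ is comparable with $1+t$. Integrating $v$ in $s$, we find a limit $\xi_\infty$ satisfying \eqref{rate}. Integrating \eqref{eq} over $[s,s+1]$ and letting $s\to\infty$, we get $\Lambda_\infty\xi_\infty+\cU'(\xi_\infty)=0$ with $\Lambda_\infty=\cU(\xi_\infty)/\cI$. Lemma \ref{lemR} completes the proof of (i).

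\subsubsection{Proof of Lemma \ref{lemC}}
The proof has three steps. We first establish two properties of $w$, then deduce (a), and finally (b).

{\em Step 1}. Put $a=-3\delta/4>0$, $\mathfrak f(w)=\pi w^3-a$ and $\mathfrak F(w)=\frac\pi4w^4-aw$. Then $w''+2w'/r+\mathfrak f(w)=0$. Let $V=3\pi w^2$ in $B$ and $V=0$ outside. We claim that
\be\label{V6}
r^2V<6,
\ee
and that the radial solution of $\Delta\varphi+V\varphi=0$ with $\varphi(0)=1$ has at most one zero in $(0,1]$.

The function $w'^2/2+\mathfrak F(w)$ is nonincreasing and is positive at $r=1$. At a critical point of $w$ we therefore have $\mathfrak F(w)>0$, hence $\mathfrak f(w)>0$, and the point is a strict local maximum. It follows that $w'<0$ on $(0,1]$. The Pohozaev function
\[
P=r^3w'^2+r^2ww'+2r^3\mathfrak F(w)\quad\text{satisfies}\quad P'=r^2w\big(\tfrac\pi2w^3-5a\big).
\]
So $P'$ changes sign at most once, from positive to negative. As $P(0)=0$ and $P(1)>0$, we get $P>0$ on $(0,1]$. For $h=-rw'/w$ we compute
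\[
r^2w^2h'=P+r^3\big(\tfrac\pi2w^4+aw\big)>0 .
\]
Thus $h$ increases from $0$ to $\infty$ on $[0,1)$.

The function $rw$ has its maximum at the point $r_0$ where $h=1$. Let $w_0=w(r_0)$. Since $P(r_0)=2r_0^3\mathfrak F(w_0)>0$, we have $a<\pi w_0^3/4$. The function $-w'(r)/r=\int_0^1x^2\mathfrak f(w(rx))\,dx$ is decreasing and equals $w_0/r_0^2$ at $r_0$. Hence $w(r_0x)\ge w_0\big(1+\frac12(1-x^2)\big)$ for $0\le x\le1$, and
\[
\frac{w_0}{r_0^2}\ge\pi w_0^3\int_0^1x^2\Big(1+\frac32(1-x^2)+\frac34(1-x^2)^2-\frac14\Big)dx=\frac{213}{420}\,\pi w_0^3 .
\]
So $\pi r_0^2w_0^2<2$, which is \eqref{V6}.

Suppose that $\varphi$ has first and second zeros $r_1<r_2\le1$. Let $h_1=h(r_1)$ and $\psi=rw'+h_1w$. Then $\psi(r_1)=0$, $\psi<0$ on $(r_1,1]$, and
\[
\chi:=(\Delta+V)\psi=2\pi(h_1-1)w^3+(h_1+2)a,\qquad \big(r^2(\varphi\psi'-\varphi'\psi)\big)'=r^2\varphi\chi .
\]
Integration over $(0,r_1)$ shows that $\chi$ vanishes somewhere in that interval. This forces $h_1<1$, so $\chi$ is increasing, and positive on $[r_1,1]$. Integration over $(r_1,r_2)$ then gives
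\[
0>\int_{r_1}^{r_2}r^2\varphi\chi\,dr=-r_2^2\varphi'(r_2)\psi(r_2)>0,
\]
a contradiction.

{\em Step 2}. We prove (a). For $\phi=(-\Delta)^{-1}\sigma=-\Phi[\sigma]/(4\pi)$, completing the square gives
\be\label{Qq}
\frac{Q(\sigma)}{4\pi}=\int_B\frac{(\sigma-V\phi)^2}{V}dy+q(\phi)\ge q(\phi),\qquad q(\phi)=\int_{\mathbb R^3}\big(|\na\phi|^2-V\phi^2\big)dx .
\ee
The form $Q$ is diagonal in spherical harmonics, and each component of $\sigma$ satisfies the constraints. So we may assume that $\sigma$ is a radial function times a single spherical harmonic, of degree $l$. If $l\ge2$, then $q(\phi)\ge\int(6r^{-2}-V)\phi^2dx>0$ by \eqref{V6}.

Let $\sigma_0=\dv(yw^3)$ and $\sigma_i=\pl_i(w^3)$. Applying $1+y\cdot\na$ and $\pl_i$ to \eqref{bern}, we get
\[
\tfrac43w^{-2}\sigma_0+\Phi[\sigma_0]=\bar c-\tfrac32\delta|y|^2,\qquad \tfrac43w^{-2}\sigma_i+\Phi[\sigma_i]=-\delta y_i .
\]
Hence $Q(\sigma_0)=3\delta\cI<0$ and $Q(\sigma_i)=\delta M<0$, and $\sigma$ is $Q$-orthogonal to these four functions.

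Suppose that $l\le1$ and $Q(\sigma)\le0$. Then $Q\le0$ on the two-dimensional space spanned by $\sigma$ and the $\sigma_j$ with the same angular dependence. By \eqref{Qq}, $q\le0$ on the corresponding two-dimensional space of potentials.

If $l=0$, these potentials vanish outside $B$, because $\int\sigma=\int\sigma_0=0$. But by Step 1 and Sturm's theorem, the second radial Dirichlet eigenvalue of $-\Delta-V$ in $B$ is positive. This is a contradiction.

If $l=1$, some nonzero potential in this space vanishes on $\pl B$, and hence outside $B$. The function $\pl_iw=w'y_i/r$ is annihilated by $\Delta+V$ in $B$, and $w'$ has no zero in $(0,1]$. So the first Dirichlet eigenvalue in the sector $l=1$ is positive. This is again a contradiction, and (a) follows.

{\em Step 3}. We prove (b). We first check that
\be\label{QQ}
\cQ_y(f)=Q(\sigma),\qquad \sigma=-\dv(w^3f).
\ee
Both sides are continuous on $\cH$ by \eqref{hardy} and \eqref{frac}, so let $f$ be smooth. The density $\rho_\tau$ defined by $y+\tau f$ through \eqref{dens} is the cube of the positive part of a function that is smooth in $(x,\tau)$ near $\bar B\times\{0\}$. At $\tau=0$ we have $\pl_\tau\rho_\tau=\sigma$. Differentiating $\int(3\rho_\tau^{4/3}+\frac12\rho_\tau\Phi[\rho_\tau]+\frac\delta2|x|^2\rho_\tau)dx$ twice and using \eqref{bern}, we get $\cQ_y(f)=Q(\sigma)+\bar c\int\pl_\tau^2\rho_\tau\,dx$. The last integral vanishes since the mass is constant.

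If (b) fails, there are $f_n$ with $\|f_n\|_\cH=1$ and $\limsup\cQ_y(f_n)\le0$, such that $\|\Curl f_n\|_4$, $\int w^3f_n$ and $\langle f_n,y\rangle$ tend to zero. Let $f$ be a weak limit. By \eqref{W2}, \eqref{frac} and the compactness of $\cH\subset X^0$,
\be\label{gard}
\cQ_y(f_n)=\|f_n\|_\cH^2+\tfrac13\|\dv f_n\|_4^2-\tfrac12\|\Curl f_n\|_4^2+\mathcal K(f_n),
\ee
where $\mathcal K$ is a weakly continuous quadratic form. Hence $\Curl f=0$ and $\cQ_y(f)\le0$.

The function $\sigma=-\dv(w^3f)$ satisfies the constraints in (a), so $\sigma=0$ by \eqref{QQ}. Write $f=\na p$. By \eqref{hardy} we may test $\dv(w^3\na p)=0$ with $p$, and we get $f=0$. Then \eqref{gard} gives $\liminf\cQ_y(f_n)\ge1$, a contradiction. \qed

\subsubsection{Proof of Lemma \ref{lemR}}
Pairing the equation with $\xi$ gives $\cI\Lambda=\cU(\xi)$. Since $\cU(\xi)$ depends only on the density, it suffices to show that the density is $w^3$. Suppose instead that there are solutions $\xi_n\to y$ in $C^1(\bar B)$ with densities $\rho_n\ne w^3$. Then $\Lambda_n\to\delta$ and $\rho_n\to w^3$ uniformly. In $\xi_n(B)$ the equation says that $\rho_n^{1/3}=h_n$, where
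\[
4h_n=c_n-\tfrac12\Lambda_n|x|^2-\Phi[\rho_n]\quad\text{on }\mathbb R^3
\]
for some constants $c_n$. Define $\bar h$ in the same way from $\bar c$, $\delta$ and $w^3$. Then $c_n\to\bar c$ and $h_n\to\bar h$ in $C^1_{\rm loc}$.

Fix $R>1$ with $\pl_r\bar h<0$ for $1/2\le r\le R$. For large $n$ the same inequality holds for $h_n$, and this shell contains $\xi_n(\pl B)$, where $h_n=0$. Therefore $\rho_n=(h_n)_+^3$ on $\{|x|\le R\}$.

Let $d_n=\sup_{|x|\le R}|h_n-\bar h|+|c_n-\bar c|+|\Lambda_n-\delta|>0$. Then $(\rho_n-w^3)/d_n$ is uniformly bounded, so $(h_n-\bar h)/d_n$ is bounded in $C^1$ on $\{|x|\le R\}$. Along a subsequence, $d_n^{-1}(h_n-\bar h,\,c_n-\bar c,\,\Lambda_n-\delta)$ converges uniformly to a nonzero triple $(\hat h,\hat c,\hat\Lambda)$. Also $(\rho_n-w^3)/d_n\to\sigma=3w^2\hat h\,\mathbf 1_B$, and
\[
4\hat h+\Phi[\sigma]=\hat c-\tfrac12\hat\Lambda|x|^2 .
\]
By \eqref{dens} and \eqref{con}, $\sigma$ satisfies the constraints of Lemma \ref{lemC}(a). Multiplying the last equation by $\sigma$ gives $Q(\sigma)=0$, so $\sigma=0$. Then $\hat h=0$ in $B$, so $\hat c=\hat\Lambda=0$ and $\hat h\equiv0$. This is a contradiction. \qed

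\subsubsection{Proof of Lemma \ref{lemA}}
Steps 1--3 use only \eqref{ap}. Step 4 proves the decay of $v$ in $\cH$, and Step 5 closes the higher order estimates. Put
\[
a_k^2=\sum_{|\beta|\le N-k}\big(\|\na^kL^\beta v\|_{3+k}^2+\|\na^{k+1}L^\beta\theta\|_{4+k}^2\big),\qquad
\cA^2=\sum_{k=0}^Na_k^2=\|v\|_{X^N}^2+\|\na\theta\|_{Y^N}^2 .
\]
By \eqref{ap} and \eqref{sob}, $|\na\theta|+|\na v|\le C\ep_1$. Subtracting $\delta y+\cU'(y)=0$ from \eqref{eq}, we get
\be\label{pert}
\theta_{ss}+\frac\nu2\theta_s-\cD_3S=-\delta\theta-(\Lambda-\delta)\xi-F,
\ee
where $S=W'(\na\xi)-W'(I)$ and $F=G[\xi]-G[y]$.

{\em Step 1}. We show that, for every $\mu>0$,
\be\label{grav}
\|F\|_{X^N}\le\mu\|\na\theta\|_{Y^N}+C(\mu)\|\theta\|_\cH .
\ee
By density we may take $\theta$ smooth on $\bar B$. Then $F$ is smooth on $\bar B$, by the classical regularity of volume potentials.

The map $\xi\mapsto G[\xi]$ commutes with rotations, and $L_iy=0$. So for $|\beta|\ge1$, $L^\beta F$ is a sum of terms
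\[
\int_BK^{(p)}([\xi])\big([L^{\beta_1}\theta],\dots,[L^{\beta_p}\theta]\big)w^3(z)\,dz,\qquad |\beta_1|+\dots+|\beta_p|=|\beta| .
\]
Here $|K^{(p)}([\xi])|\le C|y-z|^{-2-p}$. By \eqref{sob}, all factors except one of highest order are bounded by $C|y-z|$. Using the mean value theorem when $\beta=0$, we obtain for all $|\beta|\le N$
\[
|L^\beta F(y)|\le C\sum_{|\beta'|\le N}\int_B\frac{|[L^{\beta'}\theta]|}{|y-z|^3}w^3(z)\,dz .
\]
Since $|y-z|^{-5/2}$ is integrable, the Cauchy--Schwarz inequality and \eqref{frac} give
\be\label{tang}
\sum_{|\beta|\le N}\|L^\beta F\|\le\mu\|\na\theta\|_{Y^N}+C(\mu)\|\theta\|_{X^N}.
\ee

For a vector field $g$ and $m\ge0$,
\[
\|\na g\|_m\le C(m)\Big(\|\dv g\|_m+\|\Curl g\|_m+\sum_{|\beta|\le1}\|L^\beta g\|_m\Big).
\]
Away from the origin this holds pointwise, because $\pl_rg$ is determined by the divergence, the curl and the angular derivatives. Near the origin it is the interior div--curl estimate. Applying it to the components of $\na^{k-1}L^\beta F$ with $m=3+k$, for $k=1,\dots,N$ in turn, we get
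\be\label{dc}
\|F\|_{X^N}\le C\Big(\|\dv F\|_{Y^{N-1}}+\|\Curl F\|_{Y^{N-1}}+\sum_{|\beta|\le N}\|L^\beta F\|\Big).
\ee
Let $A=(\na\xi)^{-1}$. The matrix $\na G[\xi]A$ is the Eulerian Hessian of the potential, so it is symmetric with trace $4\pi w^3\det A$. We have
\[
\na F=\big(\na G[\xi]A-\na G[y]\big)+\big(\na G[y]+\na F\big)(I-A).
\]
As $Y^{N-1}$ is an algebra, the first two terms on the right of \eqref{dc} are at most $C\|\theta\|_{X^N}(1+\|F\|_{X^N})$. For small $\ep_1$, \eqref{grav} follows from \eqref{dc}, \eqref{tang} and \eqref{ehr}.

{\em Step 2}. We differentiate \eqref{pert} in space. Each gradient raises the weight by one:
\[
\big(\pl_i\cD_mS-\cD_{m+1}\pl_iS\big)_l=\frac{w'}{r}(y_i\pl_j-y_j\pl_i)S_{lj}+(m+1)(\pl_i\pl_jw)S_{lj}.
\]
The function $w'/r$ is smooth. Thus, for $Z=\na^kL^\beta$ of order at most $N$,
\be\label{comm}
|Z\cD_3S-\cD_{3+k}ZS|\le C\sum_{j<k,\ |\beta'|\le|\beta|+1}|\na^jL^{\beta'}S| ,
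\ee
and the left side vanishes when $k=0$.

Write $ZS=W''(\na\xi)\na Z\theta+\mathcal N_Z$. Since $W$ is invariant under conjugation by rotations, the usual chain rule holds for the $L_i$. So, if $Z$ has positive order, $\mathcal N_Z$ is a sum of terms
\[
W^{(p+1)}(\na\xi)(Z_1\na\theta,\dots,Z_p\na\theta),\qquad p\ge2,
\]
where the $Z_i$ have positive orders and share the derivatives of $Z$. If $Z$ has order zero, $\mathcal N_Z$ is a smooth function of $\na\theta$ vanishing to second order at $0$. In either case, no factor $\na\theta$ in $\na\mathcal N_Z$ carries more than $N$ derivatives. Hence \eqref{prod} and \eqref{Dm} give
\[
\|\mathcal N_Z\|_{4+k}+\|\na\mathcal N_Z\|_{5+k}+\|\cD_{3+k}\mathcal N_Z\|_{3+k}\le C\ep_1\cA .
\]
In particular, since $3+k\ge4+j$, the right side of \eqref{comm} has $\|\cdot\|_{3+k}$ norm at most $C\sum_{j<k}a_j+C\ep_1\cA$.

We estimate the right side of \eqref{pert} by \eqref{ehr}, \eqref{mod} and \eqref{grav}. It follows that $f=Z\theta$ solves
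\be\label{feq}
f_{ss}+\frac\nu2f_s-\cD_{3+k}\big(W''(\na\xi)\na f\big)=g_Z,
\ee
where, for every $\mu>0$,
\be\label{gZ}
\|g_Z\|_{3+k}+\|f\|_{3+k}\le C\sum_{j<k}a_j+C(\mu+\ep_1)\cA+C(\mu)\|\theta\|_\cH .
\ee
Define
\[
e_Z=\frac12\|f_s\|_{3+k}^2+\frac12\int_Bw^{4+k}W''(\na\xi)(\na f,\na f)\,dy .
\]
By \eqref{W2},
\be\label{eZ}
\|f_s\|_{3+k}^2+\|\na f\|_{4+k}^2\le2e_Z+\|\Curl\theta\|_{Y^N}^2+C\ep_1\cA^2 .
\ee
Pairing \eqref{feq} with $f_s$ and with $f$, we get
\begin{align}
\frac{d}{ds}e_Z&=-\frac\nu2\|f_s\|_{3+k}^2+\langle g_Z,f_s\rangle_{3+k}+O(\ep_1\cA^2),\label{en1}\\
\frac d{ds}\langle f,f_s\rangle_{3+k}&=2\|f_s\|_{3+k}^2-2e_Z+\Big\langle g_Z-\frac\nu2f_s,\,f\Big\rangle_{3+k}.\label{en2}
\end{align}
The bilinear form in \eqref{feq} is symmetric, bounded and Lipschitz in $s$. So \eqref{en1} is justified at the top order by mollification in time, as in \cite[Chapter 3, Section 8]{LM}.

{\em Step 3}. We estimate $\Curl\theta$. By \eqref{om},
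\[
\pl_sZ\Curl\theta=Z\omega-\sum\cB(Z_1\na\theta,Z_2\na v),
\]
where the sum comes from the Leibniz rule. When $Z_2$ has higher order than $Z_1$, we write the corresponding term as
\[
\pl_s\cB(Z_1\na\theta,Z_2\na\theta)-\cB(Z_1\na v,Z_2\na\theta).
\]
After this, the factor of highest order is always a derivative of $\na\theta$. Integrating from any $s_1\in[0,s]$ and using \eqref{prod}, we obtain
\be\label{curl}
\|\Curl\theta(s)\|_{Y^N}\le C\cA(s_1)+C\ep_1\cA(s)+C\int_{s_1}^s\big(\|\omega\|_{Y^N}+\|v\|_{X^{N-1}}\cA\big)d\tau .
\ee

{\em Step 4}. From now on $\nu(0)>0$ and $\la|E|\le\ep_1$. By \eqref{mod} and \eqref{id},
\be\label{nub}
|\nu-b|+|\nu_s|+|\Lambda-\delta|\le C\ep_1 .
\ee
This gives the first bound in \eqref{stage1}, and $e^{bs/2}\le\la\le e^{2bs}$.

The constraints and \eqref{om} control the three error terms in Lemma \ref{lemC}(b) for $f=v$:
\[
\int_Bw^3v\,dy=0,\qquad |\langle v,y\rangle|=|\langle v,\theta\rangle|\le\ep_1\|v\|,\qquad \|\Curl v\|_4\le\|\omega\|_4+C\ep_1\|v\|_\cH .
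\]
By \eqref{frac}, $|\cQ_\xi(f)-\cQ_y(f)|+|(\pl_s\cQ_\xi)(f)|\le C\ep_1\|f\|_\cH^2$. Therefore, for some constant $C_0$,
\be\label{coer}
\cQ_\xi(v)\ge c\|v\|_\cH^2-C_0\|\omega\|_4^2 .
\ee

By \eqref{id} and \eqref{eq}, $\cI\Lambda_s=\langle v,v_s\rangle-\frac\nu2\|v\|^2$. Differentiating \eqref{eq} in $s$ and using \eqref{nub}, we get
\be\label{veq}
v_{ss}+\frac b2v_s+\big(\cU''(\xi)+\delta\big)v=g,\qquad \|g\|\le C\ep_1\big(\|v\|+\|v_s\|\big).
\ee
Note that $\|v_s\|_{X^{N-1}}\le C\sqrt\cE$, by \eqref{pert}, \eqref{Dm} and Steps 1 and 2. Let
\[
H=\frac12\|v_s\|^2+\frac12\cQ_\xi(v)+\frac b4\langle v,v_s\rangle+\frac{b^2}{16}\|v\|^2+C_0\|\omega\|_4^2 .
\]
By \eqref{coer}, $H$ is comparable with $\|v_s\|^2+\|v\|_\cH^2+\|\omega\|_4^2$, and $H(0)\le C\cE(0)$. We pair \eqref{veq} with $v_s+\frac b4v$ and use \eqref{cauchy} and \eqref{coer}. For small $\ep_1$ this gives
\[
H_s\le-\frac b4\big(\|v_s\|^2+\cQ_\xi(v)\big)-\nu C_0\|\omega\|_4^2+C\ep_1H\le-cH .
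\]
Hence, integrating $\theta_s=v$ for the second bound,
\be\label{low}
\|v(s)\|_\cH\le Ce^{-cs}\sqrt{\cE(0)},\qquad \|\theta(s)\|_\cH\le C\sqrt{\cE(0)} .
\ee

{\em Step 5}. A bar will denote the supremum over $[0,s_*]$; these suprema are finite. By \eqref{curl} with $s_1=0$, \eqref{cauchy} and \eqref{ap},
\be\label{curl2}
\|\Curl\theta\|_{Y^N}\le C\sqrt{\cE(0)}+C\ep_1\bar\cA .
\ee
By \eqref{low}, the right side of \eqref{gZ} is at most $Cm_k$, where
\[
m_k=\sum_{j<k}\bar a_j+(\mu+\sqrt{\ep_1})\bar\cA+C(\mu)\sqrt{\cE(0)} .
\]
Let $\tilde e_Z=e_Z+\frac b4\langle f,f_s\rangle_{3+k}$. From \eqref{en1}, \eqref{en2} and \eqref{nub},
\[
\frac d{ds}\tilde e_Z+\frac b2\tilde e_Z=\Big\langle g_Z+\frac{b-\nu}2f_s,\ f_s+\frac b4f\Big\rangle_{3+k}+O(\ep_1\cA^2)\le Cm_k(\bar a_k+m_k).
\]
Thus $\tilde e_Z\le C\cE(0)+Cm_k(\bar a_k+m_k)$ on $[0,s_*]$. Summing over $\beta$ and using \eqref{eZ} and \eqref{curl2}, we get $\bar a_k^2\le Cm_k(\bar a_k+m_k)$. So $\bar a_k\le Cm_k$, and induction on $k$ yields
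\[
\bar\cA\le C(\mu+\sqrt{\ep_1})\bar\cA+C(\mu)\sqrt{\cE(0)} .
\]
Fixing $\mu$ and $\ep_1$ small, we obtain $\bar\cA\le C\sqrt{\cE(0)}$. With \eqref{ehr}, \eqref{low} and \eqref{cauchy}, this gives $\cE\le C\cE(0)$. The last bound in \eqref{stage1} follows from \eqref{int}, \eqref{low} and $\la\le e^{2bs}$. \qed

\subsubsection{Proof of Lemma \ref{lemB}}
Steps 1--3 above remain valid. Since $\nu\ge-2b$, \eqref{en1} and \eqref{gZ} give $\frac d{ds}e_Z\le C\cE$, and \eqref{cauchy} gives $\|\omega(s)\|_{Y^N}\le e^{b\ell}\|\omega(s_1)\|_{Y^N}$. Also $\frac d{ds}\|\theta\|_{X^N}^2\le\cE$. We sum \eqref{eZ} over $Z$, insert \eqref{curl}, and absorb the terms $C\ep_1\cA(s)^2$. The result is
\[
\cE(s)\le C(\ell)\cE(s_1)+C(\ell)\int_{s_1}^s\cE\,d\tau ,
\]
and Gronwall's inequality proves the lemma. This completes the proof of Theorem \ref{thm1}. \qed

\subsection{Proof of Theorem \ref{thm2}}
Since $|\na\theta|\le C\ep_0$ on the convex set $\bar B$, the map $\eta(\cdot,t)$ is a diffeomorphism. It defines a solution of \eqref{EP}, and \eqref{pv} follows from \eqref{dens} and $w'(1)<0$.

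As $\xi_\infty$ preserves $w^3dy$, we have $\cU(\xi_\infty)=\delta\cI$. So $\nu\to b$ by the second identity in \eqref{id}. The third identity and \eqref{stage1} give
\[
0\le b-\nu(s)=\frac1{2\cI}\int_s^\infty\|v\|^2d\tau\le C\mathscr G(t).
\]
Integrating $(\la^{3/2}-\bar\la^{3/2})_t=\frac32(\nu-b)$, we obtain $|\la/\bar\la-1|\le C\mathscr G(t)$. With \eqref{rate} and $X^{N-1}\subset C^1(\bar B)$, this yields
\[
\big\|\bar\la^{-1}(\eta-\vartheta)-\xi_\infty\big\|_{C^1(\bar B)}\le C\mathscr G(t).
\]
This contains \eqref{e3}, and it gives the statement about $\Gamma(t)$ because $\xi_\infty(\pl B)=\pl B$. It also gives \eqref{e1}, since $\rho(\eta,t)/\bar\rho(\bar\eta,t)=\det\na\bar\eta/\det\na\eta$. Finally, \eqref{e2} follows by comparing $u(\eta,t)-\vartheta_1=\la^{-1/2}(\nu\xi+v)$ with $\bar u(\bar\eta,t)=b\bar\la^{-1/2}\xi_\infty$. \qed

\section{The collapsing motions}
When $\delta<0$ and $\dot\la(0)\le0$, the solution \eqref{GW} shrinks to a point in finite time. Goldreich and Weber \cite{GW} proposed it as a model for collapsing stellar cores and computed its linear modes. In this section we describe the nonlinear flow near it.

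We keep the variables of Section \ref{sec2}, without the normalization $\la(0)=1$. A solution of \eqref{lag} is called \emph{homologous} if $\eta=\vartheta(t)+\la(t)\xi(y)$, where $\la^2\ddot\la=\delta$ and $\xi$ is a diffeomorphism of $\bar B$ preserving $w^3dy$. In Eulerian variables, such a solution is \eqref{GW} up to a Galilean transformation.

\subsection{Main results}
\begin{thm}\label{thm3}
Let $\ep_0$ be as in Theorem \ref{thm1}.

{\rm(i)} Let $\eta$ solve \eqref{lag} on $[0,T)$, with $\la(t)\to0$ as $t\to T$. If $\cE(t_n)\le\ep_0^2$ for some sequence $t_n\to T$, then $\eta$ is homologous.

{\rm(ii)} Let $\cE(0)\le\ep_0^2$ and $\dot\la(0)\le0$. If the solution is not homologous, then $\cE(t)>\ep_0^2$ at some time $t$ in its interval of existence, however small $\cE(0)$ is.
\end{thm}

\begin{rmk}
Theorem \ref{thm3} is stated in the norm $\cE$. It does not describe the solution after it has left the neighborhood. In particular, the final fate of the solutions in Theorem \ref{thm1}{\rm(iii)} is not determined here.
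\end{rmk}

\subsection{Proof of Theorem \ref{thm3}}
The quantities $\cE$, $\|v\|$ and $\la E$ are invariant under scaling and under time reversal.

For (i), choose $t_*<T$ with $\la|E|<\ep_1$ on $[t_*,T)$, and consider $t_n>t_*$. By \eqref{mod}, $\nu(t_n)\ne0$. If $\nu(t_n)>0$, we rescale and apply Theorem \ref{thm1} and Lemma \ref{lemA} from time $t_n$. They show that $\la$ increases on $[t_n,T)$, which is impossible. So $\nu(t_n)<0$, and the same results apply to the time-reversed solution starting at $t_n$. They give
\[
\cE(t)\le C\ep_0^2,\qquad \|v(t)\|\le C\ep_0\Big(\frac{\la(t_n)}{\la(t)}\Big)^{3\kappa/2},\qquad t_*\le t\le t_n .
\]
Letting $n\to\infty$, we get $v=0$ on $[t_*,T)$. By \eqref{eq} and Lemma \ref{lemR}, the solution is homologous there. By uniqueness it is homologous on $[0,T)$.

For (ii), suppose that $\cE\le\ep_0^2$ on the whole maximal interval of existence. By \eqref{mod}, $\la^2\ddot\la\le\delta/2<0$. So $\la$ decreases and the interval is finite. Also $\nu$ stays bounded by \eqref{mod}, so the solution can be continued unless $\la\to0$. Hence $\la\to0$, and by (i) the solution is homologous, contrary to the assumption. \qed

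\end{document}
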